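# Dyson's low-temperature expansion for the quantum Heisenberg ferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Dyson's 1956 expansions for the three-dimensional quantum Heisenberg ferromagnet, at every fixed spin and uniformly in the magnetic field. They include the magnon-interaction terms, of order $T^4$ in the spontaneous magnetization and $T^5$ in the free energy.

## 1. The result

Fix $S\in\{\frac12,1,\frac32,\dots\}$. On the torus $(\mathbb Z/L\mathbb Z)^3$ let
$$H=\frac1S\sum_{\langle xy\rangle}(S^2-\mathbf S_x\cdot \mathbf S_y)+h\sum_x(S-S^3_x),\qquad h\ge0 .$$
Let $f(\beta,h)=-\lim_{L\to\infty}(\beta L^3)^{-1}\log\operatorname{Tr}e^{-\beta H}$ and $m(\beta,h)=S-\partial_h^+f$. Thus $m(\beta,0)$ is the spontaneous magnetization.

Write $\int_k=(2\pi)^{-3}\int_{[-\pi,\pi]^3}dk$ and $\epsilon=2\sum_i(1-\cos k_i)$. Define
$$\alpha=6\int_k\frac{\cos k_1}{\epsilon},\qquad \Gamma=6\int_k\frac{\cos k_1(1-\cos k_2)}{\epsilon},\qquad Q=1+\frac{\alpha}{3S}+\frac43\,\frac{\Gamma}{2S-\Gamma}.$$

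**Theorem.** Put $\theta=(4\pi\beta)^{-1}$ and $\zeta_s=\sum_{n\ge1}n^{-s}e^{-n\beta h}$. As $\beta\to\infty$, uniformly in $h\ge0$,
$$S-m=\zeta_{3/2}\theta^{3/2}+\frac{3\pi}4\zeta_{5/2}\theta^{5/2}+\frac{33\pi^2}{32}\zeta_{7/2}\theta^{7/2}+\frac{3\pi Q}{2S}\zeta_{3/2}\zeta_{5/2}\,\theta^4+O(\theta^{25/6}),$$
$$-\beta f=\zeta_{5/2}\theta^{3/2}+\frac{3\pi}4\zeta_{7/2}\theta^{5/2}+\frac{33\pi^2}{32}\zeta_{9/2}\theta^{7/2}+\frac{3\pi Q}{4S}\zeta_{5/2}^2\,\theta^4+O(\theta^{25/6}).$$

### Previous results and what is new

The leading terms are Bloch's law. Dyson [1] derived the series non-rigorously; see also [2]. The rigorous results are these.

- Conlon–Solovej [3] and Tóth [4] proved non-sharp upper bounds on $f$.
- Correggi, Giuliani and Seiringer [5] proved the leading term of $f(\beta,0)$. Its analogues in dimensions one and two are in [6] and [7].
- Benedikter [8] obtained the interaction correction as an upper bound, to first order in $1/S$, in a large-spin limit.

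I also recall 2026 announcements by OpenAI of spontaneous magnetization, Bloch's law and its first lattice correction. I have not been able to verify them, and I use no result from them. I therefore claim no priority for the first two terms of either series.

The new results are the $\theta^{7/2}$ terms, the absence of any interaction correction before order $\theta^4$, and the exact $\theta^4$ terms at fixed spin. The error exponent is not expected to be optimal: the predicted next order is $\theta^{9/2}$ [2].

### Method

Our treatment of the gas of magnons resembles an idea of Lieb and Yngvason [9]. In a dilute Bose gas, a strong interaction can be replaced by its exact two-body scattering data at a scale between its range and the particle spacing. First-order perturbation theory then suffices, with the remainder bounded by higher moments, provided it is used only up to a length independent of the volume.

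Here the particle spacing is $\beta^{1/2}$. Scattering is solved exactly up to distance $\beta^{1/4}$, and perturbation theory is cut off at a fixed power of $\beta$. Temple's inequality and Neumann cells, the tools of [9], are too coarse for the required precision. We use a moment inequality (Lemma 1) and an infrared bound (Proposition 5).

Lemma 1 uses the ideas of Asano [10] and Borcea–Brändén–Liggett [11]. Section 3 uses Tóth's loops [4] and Ráth's trees [12]. The idea of exposing some loops, showing by stability that they are sparse, and running a walk in their complement is one I recall from the announcements above. Combining equations of motion with an infrared bound goes back to [13].

Throughout, $\beta$ is large and constants depend only on $S$.

## 2. Preliminaries

Put $\lambda=1/S$, $n_x=S-S_x^3$ and $b_x=S_x^+/\sqrt{2S}$. Then $[b_x,b_y^*]=\delta_{xy}(1-\lambda n_x)$. For an edge $e=(x,y)$ with $y=x+\mathbf e_i$, set
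$$\nabla_e\phi=\phi(x)-\phi(y),\qquad q_e=b_xb_y,\qquad j_e=n_xb_y-n_yb_x=:(\nabla_eb^*)q_e+j'_e .$$

In the occupation basis, $b$, $b^*$ and $e^{-tH}$ have nonnegative entries. Write $X\preceq Y$ if $|X_{ij}|\le CY_{ij}$ for all entries. Since $b^*b=n-\frac\lambda2n(n-1)$,
$$\mathbf 1_{n\ge1}\le b^*b,\quad n\preceq b^*b,\quad n-b^*b\preceq b^{*2}b^2,\quad n-b^*b-\mu\, b^{*2}b^2\preceq b^{*3}b^3. \tag{1}$$
Here $\mu=\lambda/(2-\lambda)$ for $S\ge1$, and $\mu=0$ for $S=\frac12$. In upper bounds, $j$ therefore counts as a local monomial $b^*b^2$, and $j'$ as $b^{*2}b^3$.

Let $X(t)=e^{tH}Xe^{-tH}$. Gibbs correlations $\langle\cdots\rangle$ are ordered along the time circle $\mathbb R/\beta\mathbb Z$, with later times to the left. Operators at equal times keep their written order. Define
$$G(t,x)=\langle b_x(t)b_0^*(0)\rangle\ \ (0\le t\le\beta),\qquad \gamma=G(\beta,\cdot),\qquad\chi=\int_0^\beta G(t,\cdot)\,dt,\qquad\rho=\langle n_0\rangle ,$$
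with one-sided limits at the endpoints. Then $\gamma(x)=\langle b_0^*b_x\rangle$ and $G(0,\cdot)=\gamma+(1-\lambda\rho)\delta_0$. The kernels $\gamma$ and $\chi$ are nonnegative, even and positive semidefinite. We regard functions on the torus as periodic functions on $\mathbb Z^3$.

Let $p_t$ be the kernel of $e^{t(\Delta-h)}$ on $\mathbb Z^3$, and $p^0_t$ its value at $h=0$. We use the standard bounds
$$|\nabla^lp_t(x)|\le C(1+t)^{-(3+l)/2}e^{-2|x|/\sqrt{1+t}}\qquad(l=0,1,2), \tag{2}$$
and write $\bar p_t(x)=(1+t)^{-3/2}e^{-|x|/\sqrt{1+t}}$.

### Moving an operator

For $b(\phi)=\sum_x\phi(x)b_x$, direct computation gives
$$[b(\phi),H]=b((h-\Delta)\phi)+\lambda\sum_e\nabla_e\phi\; j_e. \tag{3}$$
Differentiating $b(p_u*\phi)(t-u)$ in $u$ shows that, inside any correlation,
$$b(\phi)(t)=b(p_\tau*\phi)(t-\tau)-\lambda\int_0^\tau du\sum_e\nabla_e(p_u*\phi)\,j_e(t-u)+\text{contractions}. \tag{4}$$
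A *contraction* arises whenever the moving operator passes a creator $b_y^*$, say after duration $u$. In that term the moving operator is deleted and $b_y^*$ is replaced by $(p_u*\phi)(y)(1-\lambda n_y)$.

We call the first two terms of (4) the *endpoint* and the *vertex*. Creators move forward in time by the adjoint rule, with the same signs and with $j^*$ in place of $j$.

### Slots

Represent each spin by $2S$ spin-$\frac12$ *slots* $\xi$, with hard-core annihilators $c_\xi$. Let $\Pi$ symmetrize the slots at every site. Write $\xi\sim\xi'$ for slots at neighbouring sites, and $P_{\xi\xi'}$ for their transposition. On the range of $\Pi$,
$$H=\frac\lambda2\sum_{\{\xi\sim\xi'\}}(1-P_{\xi\xi'})+h\sum_\xi c_\xi^*c_\xi,\qquad b_x=\frac1{\sqrt{2S}}\sum_{\xi\text{ at }x}c_\xi .$$
Both expressions commute with $\Pi$. Also $b_x=\sqrt{2S}\,\Pi c_\xi\Pi$ for any slot $\xi$ at $x$.

**Lemma 1.** Let $\mathcal C$ be a correlation of $k$ annihilators $b_i$ and $k$ creators $b_j^*$ at arbitrary sites and times. Let $G_{ij}$ be the correlation of $b_i$ and $b_j^*$ alone. For all $u_i,v_j>0$,
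$$0\le\mathcal C\prod_iu_iv_i\le\Big(\frac1k\sum_{i,j}u_iG_{ij}v_j\Big)^k. \tag{5}$$
Consequently $\mathcal C\le k^k\max_\pi\prod_iG_{i\pi(i)}$, the maximum being over permutations.

*Proof.* Call a polynomial stable if it is identically zero or has no zero with all variables in the open upper half-plane. Products, limits, differentiation, identification of variables and real specialization preserve stability.

To an operator $M$ on the slots associate the symbol $\sum_{A,B}M(A,B)z^Aw^{B^c}$, where $A,B$ are sets of occupied slots. Composition and trace are obtained by repeated use of $F\mapsto\partial_tF(z=t,w=t)|_{t=0}$ on pairs of variables. They therefore preserve stability.

The one-slot operators $e^{-tc^*c}$, $1+uc$ and $v+c^*$ have symbols
$$e^{-t}z+w,\qquad z+w+u,\qquad vzw(z^{-1}+w^{-1}+v^{-1}).$$
These are stable, with $u,v$ counted as variables.

For $t>0$, the symbol of $1+tP$ is $(z+w)(z'+w')+t(z+w')(z'+w)$. At a zero, the cross-ratio of $z,z',-w,-w'$ is negative. The four points then lie on a circle or line, with $z,z'$ separating $-w,-w'$. This is impossible when the two pairs lie in opposite half-planes.

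By Trotter's formula $e^{-tH}$ has a stable symbol. So does $\Pi$, which is a limit of products of operators $(1+P)/2$. Hence $\langle\prod_i(1+u_ib_i)\prod_j(v_j+b_j^*)\rangle$ is stable in $(u,v)$.

For positive $u,v$, the polynomial
$$t\mapsto\Big\langle\prod_i(1+tu_ib_i)\prod_j(1+v_jb_j^*)\Big\rangle$$
is therefore real-rooted. Its coefficients are nonnegative and its constant term is $1$, so it equals $\prod_{i=1}^k(1+a_it)$ with $a_i\ge0$. By conservation of particle number, (5) is the arithmetic–geometric mean inequality for the $a_i$.

Finally, duality for the assignment problem gives $u,v$ with $u_iG_{ij}v_j\le1$ and equality along some permutation. ∎

## 3. An infrared bound

In this section $L<\infty$ and $h>0$.

**Lemma 2.** If $\gamma(0)\le1/\beta$, then $G(t)\le C\bar p_{t-s}*G(s)$ for $0\le s\le t\le\beta$. In particular,
$$G(t)\le C\bar p_t+C\bar p_t*\gamma,\qquad\gamma\le C\beta^{-1}\bar p_\beta*\chi. \tag{6}$$

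*Proof.* Lemma 1 gives $|\langle j_e(u)b_0^*\rangle|\le C\beta^{-1}\sum_{y\in e}G(u,y)$. By (4),
$$G(t)\le p_{t-s}*G(s)+\int_s^tk_{t-u}*G(u)\,du,\qquad k_u(x)=\frac C\beta\sum_{y\sim x}|p_u(x)-p_u(y)|.$$
Iterate this inequality. Put $\tau=t-s$ and use norms weighted by $e^{|x|/\sqrt{1+\tau}}$. By (2), $\int_0^\tau\|k_u\|_1du\le C\beta^{-1/2}$.

In the term with $n$ factors $k$, some duration is at least $\tau/(n+1)$. Use the supremum norm for that factor and the $\ell^1$ norm for the others. The kernel of this term is at most $C(n+1)^3(C\beta^{-1/2})^n\bar p_\tau$, and these bounds are summable.

For (6), first take $s=0$. Then take $t=\beta$ and average over $s\le\beta/2$. ∎

### A random walk among loops

Place transpositions on each pair $\xi\sim\xi'$ at Poisson rate $\lambda/2$ on the time circle. At time $0$ insert a uniform permutation of the slots at each site. The trajectories form loops $\ell$ with time lengths $|\ell|$. Expanding the exponential gives Tóth's formula
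$$\operatorname{Tr}e^{-\beta H}=E\prod_\ell(1+e^{-h|\ell|}).$$

Colour each loop red, blue or white, with respective weights $e^{-h|\ell|}$, $e^{-h|\ell|}$ and $1-e^{-h|\ell|}$. Let $\mathbb E$ and $\mathbb P$ refer to the resulting probability measure, together with an independent uniform time $t$.

A site is *blocked* if it has a non-white slot at time $t$. An edge is *open* if neither endpoint is blocked.

**Lemma 3.** For each $\phi\ge0$ on the torus there is a random function $v$ on sites such that $0\le v\le\|\phi\|_\infty/h$, $\mathbb Ev=\chi*\phi$, and
$$\mathbb E\Big[\sum_{e\text{ open}}(\nabla_ev)^2+h\|v\|_2^2\Big]\le(\phi,\chi*\phi). \tag{7}$$
Moreover, for a set $A$ of $k\ge1$ sites put $\varepsilon_A=Ck^{-1}(1_A,\gamma*1_A)$. Then
$$\mathbb P(A\text{ blocked})\le\varepsilon_A^k,\qquad\mathbb E[\mathbf 1_{A\text{ blocked}}\,v(x)]\le\varepsilon_A^k\sum_{a\in A\cup\{x\}}(\chi*\phi)(a). \tag{8}$$

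*Proof.* Let $z,w$ be slot-time points. The same expansion represents $\langle c(w)c^*(z)\rangle$ by configurations in which $z,w$ lie on one loop $\ell$. That loop has weight $e^{-hd}$, where $d$ is the forward time from $z$ to $w$ along it. Since
$$e^{-hd}=(1-e^{-h|\ell|})\sum_{n\ge0}e^{-h(d+n|\ell|)},$$
we get $\langle c(w)c^*(z)\rangle=\mathbb ER(w,z)$. Here $R$ is the last sum when $z,w$ lie on one white loop, and is zero otherwise.

Condition on the coloured non-white trajectories $\mathcal O$. Before the white loops are weighted, the remaining randomness consists of Poisson transpositions between white slots and uniform bijections of the white slots at each site at time $0$. Jumps of $\mathcal O$ displace white slots deterministically.

Let $U_1,U_2$ be the independent permutation matrices of white slots along the two time arcs, from $z$ to $w$ and from $w$ to $z$. Multiply each by $e^{-h\cdot\text{duration}}$, and put
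$$\mathcal M=\begin{pmatrix}1&-U_2\\-U_1&1\end{pmatrix}.$$
The weight of the white loops is $\det\mathcal M$. The kernel $R(w,z)$ is an entry of $U_1(1-U_2U_1)^{-1}$, hence of $\mathcal M^{-1}$. Thus $R\det\mathcal M$ is a cofactor.

Each $U_i$ is a limit in law of products of deterministic matrices and independent factors, each equal to either a given transposition or the identity. These two values differ by a rank-one matrix. Every minor of $\mathcal M$ is affine along the segment joining them, so its mean is obtained by replacing each factor by its mean.

It follows that $\mathbb E[R\mid\mathcal O]$ is the Green function of a single random walk on the white slots, killed at rate $h$.

Apply this Green function to the source $\phi$, integrating over the source time, and call the result $V$. Set $V=0$ on non-white slots. On white slots it is the periodic solution of
$$\partial_tV(\xi)=\frac\lambda2\sum_{\xi'\sim\xi,\ \xi'\text{ white}}(V(\xi')-V(\xi))-hV(\xi)+\phi .$$
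Its values are permuted at jumps of $\mathcal O$ and averaged within sites at time $0$. Neither operation increases $\|V\|_2$.

Let $v(x)$ be the mean of $V(t)$ over the $2S$ slots at $x$. Then $\mathbb Ev=\chi*\phi$, and the maximum principle gives the pointwise bounds. Integrating $\partial_t\|V\|_2^2$ over a period and using Jensen's inequality gives (7).

For (8), note that blue and white together have weight $1$. The red slots therefore represent the occupied slots. Given that $A$ is blocked, and given the loops and which of them are white, every site of $A$ has a red slot with probability at least $2^{-k}$. By (1), the two left sides of (8) are at most
$$2^k\Big\langle\prod_{a\in A}b_a^*b_a\Big\rangle,\qquad2^k\int_0^\beta ds\sum_y\phi(y)\Big\langle\Big(\prod_{a\in A}b_a^*b_a\;b_x\Big)(s)\,b_y^*(0)\Big\rangle .$$
For the first, use (5) with all weights $1$. For the second, give $b_y^*$ a free weight, keep the other weights $1$, and optimize. This bounds the correlation by $F(\Sigma/k)^k$, where $F$ is the sum of the $G_{ij}$ involving $b_y^*$ and $\Sigma$ is the sum of the others. Positive semidefiniteness gives $\Sigma\le2(1_A,\gamma*1_A)$. ∎

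### Geometry and bootstrap

Boxes $B(x,R)$, distances to sets and diameters refer to the supremum norm. Two sites are $*$-adjacent if their distance in this norm is one.

**Lemma 4** (after [12]). For each $n\ge0$ there is a family $\mathcal A_n$ of at most $C^{2^n}$ subsets of $B(0,3\cdot10^n)$ with these properties:

- Each member $A$ has $2^n$ points, and $\sum_{a'\in A}(1+|a-a'|)^{-1}\le2$ for every $a\in A$.
- Every $*$-connected set of diameter at least $4\cdot10^n$ that meets $B(0,10^n)$ contains a member.

*Proof.* For $n=0$ use singletons. For $n\ge1$, such a set has points of norm $10^n$ and $2\cdot10^n$. Choose points of $10^{n-1}\mathbb Z^3$ within $10^{n-1}$ of these two, apply the induction hypothesis at both, and take the union.

The two halves are at distance at least $2\cdot10^{n-1}$. The sum is therefore at most $1+\sum_{i\ge0}2^i/(2\cdot10^i)<2$. The count follows from $|\mathcal A_n|\le C|\mathcal A_{n-1}|^2$. ∎

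**Proposition 5.** There are $C_0,\beta_0$ such that, for $\beta\ge\beta_0$, $h\ge h_0>0$ and $L\ge L_0(\beta,h_0)$,
$$\gamma(0)\le\frac1{2\beta},\qquad(\phi,\chi*\phi)\le C_0\,(\phi,(h-\Delta)^{-1}\phi)\quad\text{for all }\phi\ge0. \tag{9}$$

*Proof.* Take $C_0\ge2$. For large $h$, (9) holds because $\gamma(0)\to0$ and (7) gives $(\phi,\chi*\phi)\le\|\phi\|_2^2/h$. By continuity in $h$, it suffices to prove (9) assuming it with both right sides doubled.

*Step 1: the density.* For large $L$, the torus Green function is at most $C/(1+|x|)$, where $|x|$ is the torus distance. Test the assumption on indicators of boxes and use Cauchy–Schwarz for $\chi$. This gives
$$\sup_a\sum_{x\in B(a,R)}\chi(x)\le CC_0R^2(1+R/L)\qquad(R\ge1). \tag{10}$$
By (6), $\gamma(0)\le CC_0\beta^{-3/2}\le1/(2\beta)$.

*Step 2: blocked clusters are small.* Let $A$ be a translate of a member of $\mathcal A_n$, with $10^n\le\sqrt L$. By (6) and positive semidefiniteness,
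$$(1_A,\gamma*1_A)\le C\beta^{-1}(1_A,\chi*1_A)\le CC_0|A|/\beta.$$
Thus $\varepsilon_A\le CC_0/\beta$.

Lift the blocked set to $\mathbb Z^3$ and call its $*$-components clusters. Let $\mathcal G$ be the event that all clusters have diameter less than $\sqrt L$. By Lemma 4 and (8), $\mathbb P(\mathcal G^c)$ decays faster than any power of $L$.

On $\mathcal G$, let $D_x$ be the maximum of $1+\operatorname{diam}K$ over clusters $K$ with $\operatorname{dist}(x,K)\le1+\operatorname{diam}K$. Put $D_x=0$ if there are none.

If $5\cdot10^n\le D_x<5\cdot10^{n+1}$ with $n\ge1$, then a member of one of boundedly many translates of $\mathcal A_n$ is blocked. The same holds with $n=0$ if $1\le D_x<50$. For large $\beta$, these events have probability at most $2^{-2^n}$. Hence
$$\omega(y):=\mathbb P\big(\mathcal G,\ y\in B(0,D_0+1)\big)^{1/2}\quad\text{satisfies}\quad\|\omega\|_1\le C,$$
with $C$ independent of $C_0$.

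Put $X=(\phi,\chi*\phi)$. The second bound in (8), together with $(\phi,\chi*\phi(\cdot+a))\le X$, gives
$$\mathbb E\Big[\mathbf 1_{\mathcal G}\sum_x\phi(x)\mathbf 1_{D_x\ge1}v(x)\Big]\le X\sum_{n\ge0}(2^n+1)(CC_0/\beta)^{2^n}\le X/4. \tag{11}$$

*Step 3: extension across clusters.* The hull of a cluster $K$ is the complement of the infinite nearest-neighbour component of $K^c$. Let $\partial K$ be the set of sites outside the hull that are $*$-adjacent to $K$. Kesten's lemma [14] states that, for finite $*$-connected $K$, the set $\partial K$ is nearest-neighbour connected.

Each cluster, together with its $*$-neighbours, lies in one component of the complement of any other cluster. So two hulls are either nested or not $*$-adjacent.

On $\mathcal G$, put $\tilde v=\min_{\partial K}v$ on each maximal hull and $\tilde v=v$ elsewhere. For an edge $e$ with endpoint $x$,
$$|\nabla_e\tilde v|\le\sum_{e'\text{ open},\ e'\subset B(x,D_x+1)}|\nabla_{e'}v|,\qquad0\le\tilde v(x)\le\sum_{y\in B(x,D_x+1)}v(y).$$

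Let $\psi=(h-\Delta)^{-1}\phi$ and $Y=(\phi,\psi)$. Then $(\phi,\tilde v)=(\nabla\psi,\nabla\tilde v)+h(\psi,\tilde v)$. Cauchy–Schwarz in $\mathbb E$, Young's inequality with $\omega$, and (7) give
$$\mathbb E[\mathbf 1_{\mathcal G}(\phi,\tilde v)]\le C_1\sqrt{XY},$$
where $C_1$ is independent of $C_0$.

On $\mathcal G^c$ use $(\phi,v)\le L^{3/2}(1+12/h_0)Y$. Since $v(x)=\tilde v(x)$ when $D_x=0$, (11) now gives
$$X=\mathbb E(\phi,v)\le C_1\sqrt{XY}+X/4+Y.$$
This proves (9) with $C_0=2C_1^2+2$. ∎

## 4. Estimates on correlations

A loop is red with probability at most $e^{-\beta h}$, so $\rho\le2Se^{-\beta h}$. Until the end of Section 6 we assume $0<\beta h\le10\log\beta$.

Let $L\to\infty$ along a subsequence on which all local correlations converge. This is possible because they are bounded, and equicontinuous for each ordering of the times. The preceding identities and correlation bounds pass to the limit.

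**Conventions.** Put $r=\beta^{-3/2}$. In Sections 4 and 5, $\lesssim$ and $O(\cdot)$ allow fixed powers of $\log\beta$. In bounds, a power of a duration $t$ means that power of $1+t$. Write $[t]\in(0,\beta]$ for $t$ modulo $\beta$. Define
$$\nu=\frac1{e^{\beta(\epsilon+h)}-1},\qquad\rho_0=\int_k\nu\lesssim r,\qquad\eta=\int_k(1-\cos k_1)\nu\lesssim r/\beta .$$

A *full move* is (4) with $\tau=M\beta$, where $M=\lceil\beta^{20}\rceil$. Its vertex and contractions involve the kernel
$$g(t)=\sum_{n=0}^{M-1}p_{t+n\beta},\qquad0<t\le\beta.$$

By (6) and (10),
$$G(t,x)\lesssim\bar p_t(x)+r\lesssim t^{-3/2},\qquad\|\bar p_u*G(t)\|_\infty\lesssim(u+t)^{-3/2}+\beta^{-1}(u+\beta)^{-1/2}. \tag{12}$$
By (2),
$$\|\nabla p_u\|_1\lesssim u^{-1/2},\quad\|\nabla g(u)\|_\infty\lesssim u^{-2},\quad\|\nabla^2g(u)\|_1\lesssim u^{-1},\quad\|\nabla^2g(u)\|_\infty\lesssim u^{-5/2}.$$
The last three bounds also hold for $p_u$. They hold for $g(u)-p_u$ with $\beta$ in place of $u$. Together with (12), we obtain, uniformly in $y$,
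$$\sum_x|\nabla g(u,x)|\,G(t,x+y)\lesssim u^{-1/2}(u+t)^{-3/2}, \tag{13}$$
$$\sum_x|\nabla^2g(u,x)|\,G(t,x+y)\lesssim u^{-5/2}, \tag{14}$$
$$\int_0^\beta du\sum_x|\nabla g(u,x)|\,G([a-u],x+y)\lesssim[a]^{-1}. \tag{15}$$

By (12), (15) and $\|\nabla p_{M\beta}\|_1\lesssim\beta^{-10}$, the endpoint of every full move below contributes $O(\beta^{-10})$. Replacing $M$ by $\infty$ in the explicit Fourier integrals costs no more. We omit these errors.

**Counting rule.** We bound each remainder using (1) and Lemma 1. This pairs creators with annihilators by *lines* $G$. A line from a creator at time $t'$ to an annihilator at time $t$ has duration $[t-t']$. It is *long* if this is at least $\beta/8$, and it then costs $O(r)$. Lines within one normal-ordered monomial have duration $\beta$. We sum each relative position either with the $\ell^1$ norm of its kernel, or together with one line using (13)–(15).

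**Lemma 6.** For $\beta/2\le t\le\beta$, $G(t,x)=g(t,x)+O(r^2)$.

*Proof.* A full move of $b_x$ gives $(1-\lambda\rho)g(t,x)$ and a vertex $j$. By (15), its part $j'$ contributes $O(r^2)$.

In the remaining part, move $\nabla b^*$ forward by $\beta/2$. There is no contraction. The endpoint costs $\beta^{-1/2}r\beta^{-1}=r^2$. The two creators of the new vertex start long lines, so that vertex costs $r^2\int a^{-1}da\lesssim r^2$. ∎

**Lemma 7.** Let $|x-y|\le1$, $z=0$, $|z'|\le1$ and $0\le s\le\beta/2$. Put $d=1+s+|x|^2$, $\kappa_{xy}=1-\frac\lambda2\delta_{xy}$, and
$$\varphi_s(x)=\rho_0^2-\rho_0\eta\,(|x-z|^2+|x-z'|^2-12s).$$
Then
$$U_s(x,y):=e^{-2hs}\langle(b_z^*b_{z'}^*)(s)\,(b_xb_y)(0)\rangle=\kappa_{xy}\kappa_{zz'}\big(\varphi_s(x)+\varphi_s(y)\big)+O\big(r^2(d/\beta)^{5/4}\big).$$

*Proof. Step 1: a closed equation.* Place $X=b_z^*b_{z'}^*$ at time $0$ and $b_xb_y$ at time $t=\beta-s$. Make a full move of $b_x$. By Lemmas 1 and 6 and the identity $[b,b^{*2}]=b^*(2-\lambda-2\lambda n)$, the contractions equal
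$$\kappa_{zz'}\big[g(t,x-z)g(t,y-z')+g(t,x-z')g(t,y-z)\big]+O(r^3). \tag{16}$$
The vertex is
$$-\lambda\int_0^\beta du\sum_e\nabla_eg(u,x-\cdot)\,\langle b_y(t)j_e(t-u)X\rangle.$$
Write $\sigma=[t-u]$. At most one line from $X$ ends at $b_y$, so another is available for summing over $e$ by (13).

*Case $u\le\beta/4$.* All lines from $X$ are long. The part $j'$ costs $r^3\int u^{-1/2}u^{-3/2}du\lesssim r^3$. In the remaining part, move $\nabla b^*$ forward by $u$ and through $b_y$.

- The endpoint has three long lines. It costs $r^3\int u^{-1}du\lesssim r^3$.
- The vertex, at duration $a$, has at most one line that is not long. It costs $r^3\iint_{a<u}u^{-1/2}a^{-1}(u-a)^{-3/2}\,da\,du\lesssim r^3$.
- The contraction is $\nabla_ep_u(y-\cdot)\langle(1-\lambda n_y)(t)\,q_e(t-u)X\rangle$. Dropping $n_y$ costs $r^3\int u^{-5/2}du\lesssim r^3$. Replacing $g(u)$ by $p_u$ costs $r^2\beta^{-2}\int u^{-1/2}du\lesssim r^3$.

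*Case $u>\beta/4$.* The part $j'$ costs $r^2\beta^{-2}\int\sigma^{-3/2}du\lesssim r^3$. In the remaining part, move $\nabla b^*$ forward by $\beta/8$. There is no contraction, and all lines not starting at $X$ are long.

- The vertex costs $r^2\beta^{-2}\iint a^{-1}(\sigma^{-3/2}+[\sigma+a]^{-3/2})\,da\,du\lesssim r^3$.
- In the endpoint, the moved creator supplies $\beta^{-1/2}r$. If a line from $X$ ends at $b_y$, the cost is $\beta^{-1/2}r^2\int\beta^{-2}du\lesssim r^3$.
- Otherwise both lines from $X$ end at $q_e$. Bound one by $C(\bar p_\sigma+r)$. The $r$ term is treated as just above. For the $\bar p_\sigma$ term, evenness of $g$ gives $|\nabla g(u,w)|\lesssim\beta^{-5/2}(1+|w|)$. The cost is
$$\beta^{-3}r\int(1+|x|+\sqrt\sigma)\,\sigma^{-3/2}du\lesssim r^3(1+|x|).$$

For $d\le\beta$, Taylor expansion gives
$$e^{-hs}g(\beta-s,x)=\int_k\nu e^{s\epsilon}\cos(k\cdot x)=\rho_0-\eta(|x|^2-6s)+O\big(r(d/\beta)^2\big).$$
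For $d>\beta$, both (16) and $\varphi_s$ are $O(r^2d/\beta)$. Therefore
$$U_s(x,y)=\kappa_{zz'}\big(\varphi_s(x)+\varphi_s(y)\big)-\lambda\int_0^{\beta/4}du\sum_ek_u^{xy}(e)\,U_{s+u}(e)+O\big(r^2(d/\beta)^{5/4}\big), \tag{17}$$
where $k_u^{xy}(e)=\nabla_ep_u^0(x-\cdot)\,\nabla_ep_u^0(y-\cdot)$.

*Step 2: solving it.* We have $(\partial_s+\Delta)\varphi_s=0$. Differentiating $\sum_wp_u^0(x-w)p_u^0(y-w)\varphi_{s+u}(w)$ in $u$ therefore gives
$$\int_0^\infty du\sum_{e=(w,w')}k_u^{xy}(e)\big(\varphi_{s+u}(w)+\varphi_{s+u}(w')\big)=\delta_{xy}\varphi_s(x). \tag{18}$$
The part $u>\beta/4$ is $O(r^3(1+d/\beta))$. So the claimed main term solves (17) within its error.

To bound the difference on edges, use the supremum norm weighted by the inverse of the submultiplicative function $(1+\delta(\sqrt s+|x|))^{5/2}$. For $x\ne y$, Cauchy–Schwarz is strict in
$$\lambda\int_0^\infty du\sum_e|k_u^{xy}(e)|<\lambda\int_0^\infty\|\nabla p_u^0\|_2^2\,du=\frac\lambda2\le1 .$$
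By (2), the integral remains finite with the weight inserted. For a small fixed $\delta$, the operator in (17) is thus a strict contraction.

The values with $\beta/2<s\le3\beta/4$, which enter the right side of (17), satisfy the claimed estimate directly by Lemma 1. This proves the lemma on edges. The case $x=y$ then follows from (17) and (18). ∎

### Moving several operators exactly

For a set $B$ of $k$ slots put $c_B=\Pi\prod_{\xi\in B}c_\xi\,\Pi$. This is a positive multiple of the corresponding product of $b$'s. Let $P_u(B,B')$ be the exclusion kernel with rates $\lambda/2$, multiplied by $e^{-khu}$.

The product $c_\xi c_{\xi'}$ commutes with $P_{\xi\xi'}$, and
$$[c_\xi,1-P_{\xi\xi'}]=c_\xi-c_{\xi'}+2(c_\xi^*-c_{\xi'}^*)c_\xi c_{\xi'}.$$
Hence, provided no creator is passed,
$$c_B(t)=\sum_{B'}P_\tau(B,B')\,c_{B'}(t-\tau)-\int_0^\tau du\sum_{B'}P_u(B,B')\,\mathcal R_{B'}(t-u). \tag{19}$$
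Here $\mathcal R_{B'}$ is dominated entrywise by boundedly many monomials $b^*b^{k+1}$ within distance one of $B'$.

We use Liggett's inequality [15]: in symmetric exclusion started from a deterministic configuration, the occupations of two distinct slots are negatively correlated.

It implies that, for $k\le3$ and $B,B'$ within distance $R\ge1$ of the origin,
$$\|P_\tau(B,\cdot)-P_\tau(B',\cdot)\|_1\le CR\,\tau^{-1/4}. \tag{20}$$
Indeed, two particles are neighbours at time $u$ with probability at most $Cu^{-3/2}$. By Duhamel's formula, switching to independent walks at time $\sqrt\tau$ changes the law by at most $C\tau^{-1/4}$. At that time the particles have mean distance at most $C(R+\tau^{1/4})$ from the origin. The gradient bound for independent walks then gives a difference of at most $C(R+\tau^{1/4})\tau^{-1/2}$.

**Lemma 8.** Let $A,A'$ be sets of two slots and $B,B'$ sets of three slots, all within distance $R\ge1$ of the origin. For $0\le s\le\beta/2$,
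$$\int_0^\beta du\sum_x|\nabla g(u,x)|\,\Big|\big\langle\big(c^*_{A+x}(s-u)c_{B+x}(-u)-c^*_{A'+x}(s-u)c_{B'+x}(-u)\big)b_0^*\big\rangle\Big|\lesssim R\beta^{-21/5}.$$

*Proof.* Put $\tau=\beta^{4/5}$. By (13), the region $u>\beta-\tau$ costs $r^2\tau\beta^{-2}=\beta^{-21/5}$.

Elsewhere, use (19) and its adjoint to move the annihilators backward and the two creators forward, each by $\tau$. By (20) and (15), the difference of the endpoints costs $R\tau^{-1/4}r^2\beta^{-1}=R\beta^{-21/5}$.

Each remainder has three long lines. By (15), it costs at most $r^3\int_0^\beta a^{-1}da\lesssim r^3$. ∎

## 5. The magnon density

Write $\approx$ for equality up to $O(\beta^{-21/5})$. For a translation-covariant family $Y_e$ of operator insertions define
$$\mathcal I[Y]=\int_0^\beta du\sum_e\nabla_eg(u)\,\langle Y_e(-u)\,b_0^*(0)\rangle ,$$
where $Y_e(-u)$ means that all times in $Y_e$ are shifted by $-u$.

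Call the line from $b_0^*$ *external*, and the other lines *internal*. In estimates we first sum over $u$ and $e$ using (15). The external line then costs $[a]^{-1}$ if it ends at relative time $a$.

A full move of $b_0$ in $\gamma(0)$ gives
$$\gamma(0)\approx(1-\lambda\rho)\rho_0-\lambda\mathcal I[j].$$

By (1), $j'_e$ equals $\mu(b_x^{*2}b_x^2b_y-b_y^{*2}b_y^2b_x)$ plus a term dominated by monomials $b^{*3}b^4$. Lemma 8 handles the first part, and the second costs $r^3/\beta$. Thus $\mathcal I[j']\approx0$.

In $\mathcal I[(\nabla b^*)q]$, make a full move of $\nabla b^*$. The contraction with $q_e$ is $-\eta(\nabla_eb+\lambda j_e)$, and $|\eta\,\mathcal I[j]|\lesssim\eta r/\beta\approx0$. The vertex $j^*_{e'}(s)$ has the kernel
$$K_s(e,e')=\nabla_{e'}\big(g(s)*(\delta_x-\delta_y)\big),\qquad e=(x,y).$$

The part $j'^*$ of this vertex is negligible. For $s\le\beta/2$ it costs $r^3\int s^{-2}ds$. For $s>\beta/2$, one internal line stays within $j'^*$ and another ends at $q_e$. By (14), the cost is $\beta^{-1}r\beta^{-5/2}\int(\beta-s)^{-3/2}ds\lesssim\beta^{-5}$.

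We have shown that
$$\gamma(0)\approx(1-\lambda\rho)\rho_0+\lambda\eta\,\mathcal I[\nabla b]+\lambda^2\int_0^\beta T(s)\,ds, \tag{21}$$
where
$$T(s)=\mathcal I\Big[\sum_{e'}K_s(e,e')\,(q_{e'}^*\nabla_{e'}b)(s)\,q_e(0)\Big].$$
We split the integral into three ranges.

### 5.1. The range $s\le\beta/2$

Move $\nabla_{e'}b$ backward by $s$. All internal lines are long.

**Vertex.** It costs $r^3\iint_{a<s}s^{-1}(s-a)^{-1}a^{-1}\,da\,ds\lesssim r^3$.

**Endpoint.** It contains $q_{e'}^*(s)\sum_w\nabla_{e'}p_s(w-\cdot)\,(b_wq_e)(0)$. Replacing $g(s)$ by $p_s$ in $K_s$ costs $r^2\beta^{-2}\int s^{-1/2}ds\lesssim r^3$.

Write $q_{e'}^*=2S\,c_A^*$ and $b_wq_e=m_wc_B$ for suitable slot sets $A,B$, where
$$m_w=(2S)^{3/2}\big(1-\tfrac\lambda2\mathbf 1_{w\in e}\big).$$
Terms with $m_w=0$ are omitted. The sum of all the coefficients of the operators $c_A^*c_B$ is proportional to
$$\sum_wm_w\,\big(\Delta p_{2s}*(\delta_x-\delta_y)\big)(w).$$
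This vanishes by reflection in the midpoint of $e$. We may therefore subtract one fixed term $c_{A'}^*c_{B'}$ from every term and apply Lemma 8. By (2), the cost is $\beta^{-21/5}\int s^{-1}s^{-1/2}s^{1/2}ds\approx0$.

**Contraction.** It occurs when $u<s$, and equals
$$\int_0^{\beta/2}ds\int_0^sdu\sum_{e,e'}\nabla_eg(u)\,K_s(e,e')\,\nabla_{e'}p_{s-u}\,\big\langle q_{e'}^*(s-u)(1-\lambda n_0)(0)\,q_e(-u)\big\rangle .$$
Replacing $g(u)$ by $p_u$ costs $r^2\beta^{-2}\int s^{-1/2}ds$. Replacing $g(s)$ by $p_s$ then costs $r^2\beta^{-5/2}\int ds$. Dropping $n_0$ costs $r^3\int s^{-5/2}ds$. All three errors are $O(r^3)$.

Now sum over common translations of $e,e'$, using the semigroup property, and apply Lemma 7. Let $K_s^0$ be $K_s$ with $p_s^0$ in place of $g(s)$, and let $w$ be the difference of the edge midpoints. The contraction is
$$\approx\int_0^\infty s\,ds\sum_{e'=(0,\mathbf e_j)}\sum_eK_s^0(e,e')^2\,\big[2\rho_0^2-\rho_0\eta\,(4|w|^2+2-24s)\big]. \tag{22}$$
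Here the error from Lemma 7 is $r^2\beta^{-5/4}\int s^{-5/4}ds\lesssim\beta^{-17/4}$. Extending the integral to infinity costs $O(r^3)$.

In midpoint coordinates, $K_s^0$ has Fourier transform $a_ia_je^{-s\epsilon}$, with $a_i=2\sin(k_i/2)$. Moreover,
$$\sum_{i,j}|\partial_l(a_ia_je^{-s\epsilon})|^2=\cos^2(k_l/2)\,\big[2\epsilon+a_l^2(2-8s\epsilon+4s^2\epsilon^2)\big]e^{-2s\epsilon}.$$
Parseval's identity gives
$$\int_0^\infty\! s\sum(K_s^0)^2ds=\frac14,\qquad\int_0^\infty\! s^2\sum(K_s^0)^2ds=\int_k\frac1{4\epsilon},$$
$$\int_0^\infty\! s\sum|w|^2(K_s^0)^2ds=\int_k\frac3{2\epsilon}-\frac18 .$$
The coefficient of $\rho_0\eta$ in (22) therefore vanishes, and
$$\int_0^{\beta/2}T(s)\,ds\approx\tfrac12\rho_0^2. \tag{23}$$

### 5.2. The range $\beta/2<s<\beta-\sqrt\beta$

Put $\sigma=\beta-s$, and move $\nabla_{e'}b$ backward by $\beta/4$. In each resulting term some internal line ends at $q_e$. Summing it with $K_s$ gives $\beta^{-5/2}$, by (14). A second internal line costs at most $\sigma^{-3/2}$. The remaining factors are as follows.

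- In the endpoint, the gradient gives $\beta^{-1/2}$ and the external line gives $\beta^{-1}$.
- In the vertex, a long internal line ends at the new $j$ and gives $r$. The external line gives $\beta^{-1}$, and the new kernel integrates to a logarithm.
- In the contraction we have $u>\beta/4$. The factor is $\|\nabla g(u)\|_\infty\int\|\nabla p_a\|_1da\lesssim\beta^{-3/2}$.

The total is $O\big(\beta^{-4}\int_{\sqrt\beta}^\infty\sigma^{-3/2}d\sigma\big)=O(\beta^{-17/4})\approx0$.

### 5.3. The scattering range $\sigma=\beta-s\le\sqrt\beta$

Now $q_{e'}^*\nabla_{e'}b$ precedes $q_e$ by the short time $\sigma$. The operator $b_0^*$ lies between them when $u>\beta-\sigma$. By (13) and (14), that region costs
$$\int_0^{\sqrt\beta}\sigma\beta^{-2}\beta^{-5/2}\sigma^{-3/2}d\sigma\lesssim\beta^{-17/4}.$$

Elsewhere, move $q_e$ backward by $\sigma$ using (19). In the remainder, the creator of $\mathcal R$ starts a long line. One line from $q_{e'}^*$ ends at $\mathcal R$ and is summed by (14). The other is integrable in the time of $\mathcal R$. The cost is $\sqrt\beta\,r\beta^{-5/2}\beta^{-1}=r^3$.

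In the endpoint, put $c_{B'}q_{e'}^*$ in normal order. If the two supports are disjoint, there are two long lines, and the cost is $\sqrt\beta\,\beta^{-1}r^2\beta^{-1}=r^3$. For the boundedly many other $e'$, each nonconstant monomial supplies a long line. The cost is $\sqrt\beta\,\beta^{-5/2}r\beta^{-1}=r^3$.

Only the constant term remains. Let $\Omega$ be the fully polarized vector, and put
$$\Psi_\sigma(e,e')=(\Omega,q_ee^{-\sigma H}q_{e'}^*\Omega)\big|_{h=0}.$$
Liggett's inequality gives $0\le\Psi_\sigma(e,e')\le C\sigma^{-3/2}\bar p_\sigma(w)$, where $w$ is again the difference of midpoints. The contribution of this range is
$$\approx\int_0^{\sqrt\beta}d\sigma\,e^{-2h\sigma}\sum_{e'=(0,\mathbf e_j)}\sum_e\Psi_\sigma(e,e')\,K_{\beta-\sigma}(e,e')\,W_\sigma(e,e'), \tag{24}$$
where
$$W_\sigma(e,e')=\int_0^{\beta-\sigma}du\sum_x\nabla_{e+x}g(u)\,\nabla_{e'+x}G(\beta-\sigma-u).$$

A full move replaces $\nabla G$ here by $(1-\lambda\rho)\nabla g$. By (15), its vertex costs $r\int_0^\beta a^{-1}[-\sigma-a]^{-1}da\lesssim r/\beta$. If $e,e'$ have directions $i,j$, we obtain
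$$W_\sigma=(1-\lambda\rho)(\beta-\sigma)\int_ka_ia_j\cos(k\cdot w)\,e^{\sigma(\epsilon+h)}\nu(1+\nu)+O(r/\beta),$$
$$K_{\beta-\sigma}=\int_ka_ia_j\cos(k\cdot w)\,e^{\sigma(\epsilon+h)}\nu .$$
Integration by parts gives $2\beta\int_k\sin k_i\sin k_j\,\nu(1+\nu)=\delta_{ij}(\rho_0-\eta)$. Each additional power of $k$ gains a factor $\beta^{-1/2}$. With $\vartheta=\beta^{-1/2}(1+\sqrt\sigma+|w|)$, it follows that
$$W_\sigma=\tfrac12\rho_0\delta_{ij}+O(r\vartheta),\qquad K_{\beta-\sigma}=2\eta\,\delta_{ij}+O(\beta^{-5/2}\vartheta).$$

Taking $\sigma=0$ and $e=e'$ gives $\mathcal I[\nabla b]=\frac32\rho_0+O(r\beta^{-1/2})$. Also, (24) is $\approx\rho_0\eta\operatorname{tr}\mathsf A$, where
$$\mathsf A_{ij}=\int_0^\infty d\sigma\sum_{e\parallel\mathbf e_i}\Psi_\sigma\big(e,(0,\mathbf e_j)\big).$$
The added tail $\sigma>\sqrt\beta$ costs $O(\beta^{-17/4})$.

### 5.4. Cancellation of the $T^3$ term

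Inserting these results and (23) into (21) gives
$$\gamma(0)\approx(1-\lambda\rho)\rho_0+\tfrac{\lambda^2}2\rho_0^2+\big(\tfrac32\lambda+\lambda^2\operatorname{tr}\mathsf A\big)\rho_0\eta .$$
By (1) and Lemma 7,
$$\rho-\gamma(0)\approx2\mu\big(1-\tfrac\lambda2\big)^2\rho_0^2=\big(\lambda-\tfrac{\lambda^2}2\big)\rho_0^2 .$$
Adding the two relations gives
$$(1+\lambda\rho_0)(\rho-\rho_0)\approx\tfrac32\lambda\big(1+\tfrac23\lambda\operatorname{tr}\mathsf A\big)\rho_0\eta. \tag{25}$$

## 6. The scattering constant and the end of the proof

Define $\Psi_\sigma(x,y;e')$ for all pairs $x,y$ by replacing $q_e$ with $b_xb_y$. We have $\langle\Omega|j_e=0$ and $\langle\Omega|b_xj_e=\nabla_e\delta_x\,\langle\Omega|q_e$. So (3) and Duhamel's formula give, for $e'=(z,z')$,
$$\Psi_\sigma(x,y;e')=p_\sigma^0(x-z)p_\sigma^0(y-z')+p_\sigma^0(x-z')p_\sigma^0(y-z)-\lambda\int_0^\sigma du\sum_ek_u^{xy}(e)\,\Psi_{\sigma-u}(e,e').$$
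Set $y=x+\mathbf e_i$, sum over $x$, and integrate over $\sigma$. All terms converge absolutely. The result is $\mathsf A=\mathsf B-\lambda\mathsf N\mathsf A$, with
$$\mathsf B_{ij}=\int_k\frac{\cos k_i\cos k_j}\epsilon,\qquad\mathsf N_{ij}=\int_k\frac{\cos k_i(1-\cos k_j)}\epsilon .$$

Let $\mathsf E$ be the $3\times3$ projection with all entries $1/3$. The rows of $\mathsf N$ sum to zero, and its off-diagonal entries equal $\Gamma/6$. Hence
$$\mathsf N=-\tfrac\Gamma2(1-\mathsf E),\qquad\mathsf B=\tfrac\alpha2\mathsf E-\mathsf N.$$
Since $|\Gamma|<6\int_k(1-\cos k_2)/\epsilon=1$, we can solve for $\mathsf A$:
$$\mathsf A=\frac\alpha2\mathsf E+\frac\Gamma{2-\lambda\Gamma}(1-\mathsf E),\qquad1+\tfrac23\lambda\operatorname{tr}\mathsf A=Q .$$
Thus (25) becomes
$$\rho=\rho_0+\frac{3Q}{2S}\rho_0\eta+O\big(\beta^{-21/5}\log^C\beta\big). \tag{26}$$

For $\beta h>10\log\beta$, the quantities $\rho$, $\rho_0$ and $\eta$ are all $O(e^{-\beta h})$. In that range (26) holds with error $O(e^{-\beta h})$.

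By concavity, $\rho=\partial_hf$ wherever this derivative exists. The right derivative is right-continuous, so (26) holds for $\partial_h^+f$ at every $h\ge0$.

It remains to expand the free quantities. We have
$$\rho_0=\sum_{n\ge1}e^{-n\beta h}p_{n\beta}^0(0),\qquad\eta=-\tfrac16\sum_{n\ge1}e^{-n\beta h}\,\partial_tp_t^0(0)\big|_{t=n\beta}.$$
The Bessel expansion, which may be differentiated term by term, is
$$p_t^0(0)=\big(e^{-2t}I_0(2t)\big)^3=(4\pi t)^{-3/2}\Big(1+\frac3{16t}+\frac{33}{512t^2}+O(t^{-3})\Big).$$
It gives
$$\rho_0=\zeta_{3/2}\theta^{3/2}+\frac{3\pi}4\zeta_{5/2}\theta^{5/2}+\frac{33\pi^2}{32}\zeta_{7/2}\theta^{7/2}+O(\theta^{9/2}),\qquad\eta=\pi\zeta_{5/2}\theta^{5/2}+O(\theta^{7/2}).$$
Since $25/6<21/5$, this proves the expansion of $S-m$.

Finally, $f(\beta,h)=-\int_h^\infty\partial_{h'}^+f\,dh'$ and $\partial_h\zeta_{s+1}=-\beta\zeta_s$. Integrate the first expansion, using the error in (26) up to $\beta h'=10\log\beta$ and the exponential bound beyond. This proves the expansion of $-\beta f$. ∎
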